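\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{exa}[lemma]{Example}
\newenvironment{exam}{\begin{exa}\rm}{\end{exa}}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1}\hspace{8pt}}{\hfill$\Box$\par\medskip}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf Step #1}\hspace{6pt}}

\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\one}{{\bf 1}}
\newcommand{\bw}{{\bf w}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cM}{{\cal M}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\RRe}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\dist}{dist}

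\begin{document}

\begin{center}
{\Large\bf Neumann and Dirichlet eigenvalues\\[2mm]
and the perimeter at one wavelength}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
Let $\Omega$ be any bounded open subset of $\R^d$ with $d\geq2$.
We prove that at every energy the Neumann counting function of $\Omega$ exceeds
the Dirichlet counting function by at least a dimensional constant times the
perimeter of $\Omega$, measured at the resolution and in the units of one wavelength.
No regularity of the boundary is needed.
For fractal and for perforated sets the resulting bounds are of higher than surface order.
Further applications concern sets of finite perimeter, inequalities between
individual eigenvalues and Dirichlet-to-Neumann operators.
\end{abstract}

\section{Introduction}\label{S1}

Weyl's two-term formula predicts that the Neumann Laplacian has more eigenvalues below
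a given energy than the Dirichlet Laplacian, and that the surplus is proportional to the
area of the boundary in units of the wavelength.
For a fractal boundary one expects a larger surplus, comparable with the number of cells of one
wavelength which meet the boundary (see Berry \cite{Ber} and Lapidus \cite{Lap}).
Both predictions are asymptotic and concern a fixed domain.
In this paper we prove a lower bound of the predicted size for every bounded open set and at every energy.

Let $d\geq2$ and let $\Omega\subset\R^d$ be non-empty, open and bounded.
Denote by $\lambda_1\leq\lambda_2\leq\ldots$ and $\mu_1\leq\mu_2\leq\ldots$ the min-max values of
$\int_\Omega|\nabla u|^2/\int_\Omega|u|^2$ on $H^1_0(\Omega)$ and on $H^1(\Omega)$.
So the $\lambda_k$ are the Dirichlet eigenvalues, and the $\mu_k$ are the Neumann eigenvalues
whenever $H^1(\Omega)$ is compactly embedded in $L_2(\Omega)$.
Set
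\[
N_D(\lambda)=\#\{k:\lambda_k\leq\lambda\}
\quad\mbox{and}\quad
N_N(\lambda)=\#\{k:\mu_k<\lambda\},
\]
where the second number may be infinite.
For $r>0$ we call
\[
\Per_r(\Omega)=\frac1r\,\sup_{|z|\leq r}|\Omega\setminus(\Omega+z)|
\]
the {\bf perimeter at scale} $r$.

\begin{thm}\label{tmain}
There exists a $c>0$, depending only on $d$, such that
\[
N_N(\lambda)-N_D(\lambda)\geq c\,\lambda^{(d-1)/2}\,\Per_{1/\sqrt\lambda}(\Omega)
\]
for every bounded open $\Omega\subset\R^d$ and every $\lambda>0$.
\end{thm}

Payne \cite{Pay} and Levine--Weinberger \cite{LW} proved that $\mu_{k+d}\leq\lambda_k$ for convex
domains, and Rohleder \cite{Roh} extended this to simply connected domains in the plane.
For general domains one has Friedlander's inequality $\mu_{k+1}\leq\lambda_k$,
see \cite{Fri}, \cite{Fil1} and \cite{Saf1}.
Growing lower bounds for $N_N-N_D$ were studied by Safarov--Filonov \cite{SF} and Safarov \cite{Saf2}.
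For a Lipschitz domain \cite{SF} gives the bound $c_\Omega\,\lambda^{(d-3)/2}$,
and the exponent $(d-1)/2$ is conjectured there in Remark~4.3.
Freitas--Gama \cite{FG} obtained the corresponding shift of the index for large $k$ when
the two-term formula is valid, and conjectured bounds which are uniform in the domain.
Filonov \cite{Fil2} studied the dependence on the dimension.
For convex domains and $\lambda=\lambda_1$, Hatcher \cite{Hat} showed that the surplus is governed
by the isoperimetric ratio.
His examples also show that this fails without convexity, so the ordinary perimeter
is not the right quantity in general.

Theorem~\ref{tmain} gives the order $\lambda^{D/2}$ for a boundary of dimension $D$ with a two-sided
density condition, and the order $\lambda^{d/2}$ of the main Weyl term for a set which is perforated at the
scale of the wavelength.
The order cannot be improved for the cube or for the Koch snowflake.
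If one only retains the isoperimetric lower bound for $\Per_r$, then one still obtains the conjectured
estimates of \cite{SF} and of \cite{FG}, Conjecture~1.
These consequences are in Section~\ref{S6}.
Our constant $c$ is not explicit, so the theorem does not decide whether $\mu_{k+d}\leq\lambda_k$
for small $k$. Moreover, $\Per_r$ does not detect slits of measure zero.

The proof is a study of the form $q(w)=\int_\Omega|\nabla w|^2-\lambda|w|^2$ on the solutions of the
Helmholtz equation.
We pull $q$ back to an auxiliary Hilbert space by a map which need not be injective.
Then we show that the new form has negative trace, and that this trace cannot be carried by few vectors.
The tools are collected in Section~\ref{S2}.
In the {\bf thin case}, where a substantial part of $\Omega$ has low density, slowly varying functions
provide the map (Section~\ref{S3}).
The {\bf thick case} is harder. Plane waves have trace zero, as in \cite{Fil1}, and one has to perturb
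them without any control on repeated reflections.
In Section~\ref{S4} we regard one coordinate as time and drive the waves by sources outside $\Omega$
in such a way that their covariance is exactly stationary. The trace then becomes computable.
In Section~\ref{S5} an interaction estimate shows that it is spread over many vectors.

All function spaces are complex, all Hilbert spaces are separable and the Fourier transform is unitary.
We write $\phi(D)$ for the multiplier with symbol $\phi$.
Constants $c,C>0$ depend only on $d$, unless we say otherwise.

\section{The form on the space of solutions}\label{S2}

By scaling we may assume that $\lambda=1$.
Write $\chi=\one_\Omega$, $P=\Per_1(\Omega)$ and $h(\xi)=|\xi|^2-1$.
Define
\[
q(w,u)=\int_\Omega\nabla w\cdot\overline{\nabla u}-w\,\overline u
\quad\mbox{and}\quad
\cS=\{w\in H^1(\Omega):q(w,u)=0\mbox{ for all }u\in H^1_0(\Omega)\},
\]
and write $q(w)=q(w,w)$.
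Let $m$ be the supremum of the dimensions of the subspaces of $\cS$ on which $q$ is negative definite.
We shall prove the following.

\begin{thm}\label{tindex}
There exists a $c>0$, depending only on $d$, such that $m\geq c\,P$.
\end{thm}

Theorem~\ref{tmain} follows by the argument of \cite{Fri}, \cite{Fil1} and \cite{Saf1}.

\medskip
\begin{pf}[Proof of Theorem~\ref{tmain}]
Let $E$ be the span of the Dirichlet eigenfunctions with eigenvalue at most $1$.
Let $W\subset\cS$ be a finite dimensional space on which $q$ is negative definite.
Then $q(E,W)=0$. So $E\cap W=\{0\}$ and $q\leq0$ on $E+W$.
Let $T$ be the bounded self-adjoint operator on $H^1(\Omega)$ which represents $q$.
Suppose that $u\in E+W$ is orthogonal to the negative spectral subspace of $T$.
Then $q(u)=0$, so $u\in E$ and $Tu=0$.
The extension of $u$ by zero is a compactly supported solution of the Helmholtz equation on $\R^d$.
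Hence $u=0$.
It follows that $N_N(1)\geq N_D(1)+\dim W$. Now apply Theorem~\ref{tindex}.
\end{pf}

From now on we assume that $m<\infty$.
Suppose that a function $X$ depends linearly on a vector $g$ in a Hilbert space $\cK$.
Then $[X]$ denotes the Hilbert--Schmidt norm of $g\mapsto X$ as a map into $L_2$.
We call a real quadratic form on $\cK$ {\bf trace class} if it is represented by a trace class operator,
and we then speak of its trace and trace norm.
For example, $g\mapsto\RRe(X,Y)$ has trace norm at most $[X]\,[Y]$.

\begin{lemma}\label{lpull}
Let $j\colon\cK\to\cS$ be linear and suppose that $q\circ j$ is trace class.
Then there are orthonormal $g_1,\ldots,g_n\in\cK$ with $0\leq n\leq m$ and
$\sum_i q(jg_i)\leq\Tr(q\circ j)$.
\end{lemma}
\begin{pf}
Take the eigenvectors with negative eigenvalue.
On their span $j$ is injective, and $q$ is negative definite on the image.
\end{pf}

\begin{lemma}\label{lper}
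One has $|\Omega\setminus(\Omega+z)|\leq(1+|z|)P$ for all $z\in\R^d$, and
\[
c\,P\leq\int(1\wedge|\zeta|^2)\,|\hat\chi(\zeta)|^2\,d\zeta
\leq\int(1\wedge|\zeta|^{3/2})\,|\hat\chi(\zeta)|^2\,d\zeta\leq C\,P.
\]
\end{lemma}
\begin{pf}
The function
$z\mapsto2|\Omega\setminus(\Omega+z)|=\|\chi(\cdot-z)-\chi\|_1=\int|e^{iz\cdot\zeta}-1|^2|\hat\chi|^2$
is subadditive. This gives the first assertion, and the identity gives the lower bound.
Averaging over $|z|\leq R$ yields $\int_{|\zeta|\geq1/R}|\hat\chi|^2\leq CRP$ for all $R\geq1$.
Sum over dyadic $R$.
\end{pf}

Next we move the form to a neighbourhood of the boundary.
Let $\theta$ be the convolution of $\chi$ with a fixed positive radial mollifier supported in the unit ball,
and set
\[
\sigma(x)=\int_{B(x,1)}|\chi(x)-\chi(x')|\,dx'.
\]
Then $|\chi-\theta|+|\nabla\theta|\leq C\sigma\leq C$ and $\int\sigma\leq CP$.
In particular $\theta\leq C\sigma$ outside $\Omega$.
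We write $[X]_\sigma=[\sigma^{1/2}X]$.
Define the Hermitian matrix $M(x)$, acting on vectors $\bw=(w,v)\in\C\times\C^d$, by
\[
(M\bw,\bw)=(\chi-\theta)(|v|^2-|w|^2)-\RRe(\overline w\,\nabla\theta\cdot v).
\]
Then $|M|\leq C\sigma$ and $|\widehat M(\zeta)|\leq C(1\wedge|\zeta|)\,|\hat\chi(\zeta)|$.

\begin{lemma}\label{lloc}
Let $w\in H^1_{\rm loc}(\R^d)$ and $v,F,f\in L_{2,\rm loc}$.
Suppose that $\nabla w=v+F$ and $\divv v+w=f$ on $\R^d$, and that $F=0$ on $\Omega$.
Then with $\bw=(w,v)$ one has
\[
q(w)=\int(M\bw,\bw)-\RRe\int\theta\,(F\cdot\overline v+f\,\overline w).
\]
\end{lemma}
\begin{pf}
Test the second equation with $\theta w$ to compute $\int\theta(|v|^2-|w|^2)$.
\end{pf}

The last tool is a case of Matsaev's weak type theorem for triangular truncation,
see \cite{GK}, Chapter~III. We include a short proof.

\begin{lemma}\label{lmat}
For $t\in\R$ let $X_t$ and $Y_t$ be Hilbert--Schmidt operators, depending measurably on $t$, such that
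$X_tY_s$ is defined and $\tau^2=\int\|X_t\|_\HS^2\,dt\int\|Y_t\|_\HS^2\,dt<\infty$.
Define $(Tf)(t)=\int_{-\infty}^tX_tY_sf(s)\,ds$ for square integrable $f$.
Then $T=T_1+T_2$, where $T_1$ has rank at most $4\tau$, $\|T_2\|\leq1$ and $\|T_2\|_\HS^2\leq8\tau$.
\end{lemma}
\begin{pf}
Rescale so that both integrals equal $\tau$ and let $Z_t$ be the column $(X_t,Y_t^*)$.
Then $T$ is a matrix entry of $(\widetilde Tf)(t)=Z_t\int_{-\infty}^tZ_s^*f(s)\,ds$.
Let $\mu>0$ and let $U(t,s)$ be the propagator of $b'=-\mu Z_t^*Z_tb$.
Solving this equation with the source $Z_t^*g(t)$ shows that $I+\mu\widetilde T$ is invertible and that
$\mu\widetilde T(I+\mu\widetilde T)^{-1}$ has the kernel $\mu Z_tU(t,s)Z_s^*\one_{t>s}$.
Since $2\mu\int_s^\infty\|Z_tU(t,s)b\|^2\,dt\leq\|b\|^2$, the square of its Hilbert--Schmidt norm is at most $\mu\tau$.
So its norm is at most $\frac12$ on a subspace of codimension at most $4\mu\tau$.
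If $f+\mu\widetilde Tf$ lies in this subspace, then $\mu\|\widetilde Tf\|\leq\|f\|$.
Hence at most $4\mu\tau$ singular values of $T$ exceed $1/\mu$.
Split the singular values at $1$.
\end{pf}

\section{The thin case}\label{S3}

Let $0<\delta\leq\frac12|B(0,1)|$ and $R_0\geq2$. Set
\[
\Omega_2=\{x\in\Omega:|\Omega\cap B(x,1)|\geq\delta\},\quad
\Omega_1=\Omega\setminus\Omega_2,\quad
\Omega_0=\{x\in\Omega:\dist(x,\Omega_2)>R_0\},
\]
and $\chi_k=\one_{\Omega_k}$.
Every unit cube meets $\Omega_1$ in a set of measure at most $C\delta$.
Moreover, $|\Omega_1|\leq CP$, since $\sigma\geq c$ on $\Omega_1$.

\begin{prop}\label{pthin}
For all $\alpha>0$ there are $\delta$, $R_0$ and $c>0$, depending only on $\alpha$ and $d$, such that
$m\geq cP$ whenever $|\Omega_0|\geq\alpha P$.
\end{prop}
\begin{pf}
Let $Z=\Omega_0+B(0,1)$, $\cK=L_2(Z)$ and $\rho(x)=(1+|x|)^{-d-2}$.
Set $V=\chi_2\,(\rho*\one_Z)$.
For fixed $z$ the set $\{x\in\Omega_2:x-z\in Z\}$ is empty if $|z|\leq R_0-1$, and its measure is always at most
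$|\Omega\setminus(\Omega+z)|+|\Omega_1|$. Therefore
\begin{equation}\label{etail}
\int V\leq CP/R_0.
\end{equation}

\step1 Let $k(x)=\exp(-\frac12\sqrt{1+|x|^2})$ and $w_0=k*g$ for $g\in\cK$.
Since $|\nabla k|\leq k/2$, the form $g\mapsto q(w_0)$ has trace
\[
\int_\Omega\int_Z(|\nabla k|^2-k^2)(x-x')\,dx'\,dx\leq-c_0|\Omega_0|
\]
with $c_0>0$ depending only on $d$.
Also $[\chi w_0]^2+[\chi\nabla w_0]^2\leq C(|\Omega_1|+\int V)\leq CP$.

\step2 We remove the source of $w_0$ from $\Omega_1$.
Fix $\psi\in C_c^\infty(\R^d)$ with $\psi(\xi)=1$ for $|\xi|\leq2$.
One has $\int\rho(x-z)\chi_1(z)\rho(z-x')\,dz\leq C\delta\rho(x-x')$.
So for small $\delta$ the Neumann series solves
\[
f=h(D)w_0+\psi(D)\chi_1f,
\]
and the kernel of $g\mapsto f$ is bounded by $C\rho(x-x')$.
Hence $\|f\|_2\leq C\|g\|$, $[\chi_1f]^2+[f]_\sigma^2\leq CP$ and $[\chi_2f]^2\leq CP/R_0$.
Put $w_1=((1-\psi)/h)(D)\chi_1f$ and $w'=w_0-w_1$. Then $h(D)w'=(1-\chi_1)f$.

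The inequalities of H\"older and Sobolev on unit cubes give
$\|\chi_1u\|_2^2\leq C\delta^{1/d}\|u\|_{H^1}^2$.
By duality $\|w_1\|_{H^1}^2\leq C\delta^{1/d}\|\chi_1f\|_2^2$.
Consequently $|q(w')|\leq C\|g\|^2$ and
\begin{equation}\label{ethin}
\Tr q(w')\leq-c_0\alpha P+C\delta^{1/(2d)}P.
\end{equation}
Moreover, $[\chi w']^2+[(w',\nabla w')]_\sigma^2\leq CP$.

\step3 It remains to solve $h(D)w_2=\chi_2f$.
For $1\leq l\leq d$ let $\kappa_l(\xi)=(1-|\xi|^2+\xi_l^2)_+^{1/2}$. This function does not depend on $\xi_l$.
The sum $\sum_l\kappa_l^2$ is bounded, Lipschitz continuous and equal to $1$ on the unit sphere.
So $b=(1-\sum_l\kappa_l^2)/h$ satisfies $|b|\leq C(1+|\xi|)^{-2}$.
Define $w_2=b(D)\chi_2f+\sum_lw^{(l)}$, where, with $t=x_l$,
\[
w^{(l)}(t)=-\int_{-\infty}^t\big(\kappa_l\sin((t-s)\kappa_l)\big)(D)\,(\chi_2f)(s)\,ds.
\]
Then $h(D)w_2=\chi_2f$.
By the Cauchy--Schwarz inequality $|\chi_2f|^2\leq CV\,(\rho*|g|^2)$.
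Thus $\chi_2f=V^{1/2}\tilde f$, where $\tilde f$ is linear in $g$ and $\|\tilde f\|_2\leq C\|g\|$.
Expand the sine in exponentials.
Then $\tilde f\mapsto\sigma^{1/2}(w^{(l)},\nabla w^{(l)})$ is a finite sum of operators as in
Lemma~\ref{lmat}, with $\tau\leq C(\int\sigma\int V)^{1/2}\leq CR_0^{-1/2}P$.
Hence there is a closed subspace $\cK_0\subset\cK$ of codimension at most $CR_0^{-1/2}P$ on which
\[
\|\sigma^{1/2}(w_2,\nabla w_2)\|_2\leq C\|g\|
\quad\mbox{and}\quad
[(w_2,\nabla w_2)]_\sigma^2\leq CR_0^{-1/2}P.
\]

\step4 The function $w=w'-w_2$ satisfies $h(D)w=(1-\chi)f$. So $jg=w|_\Omega\in\cS$.
Apply Lemma~\ref{lloc} to $w$ and to $w'$, with $F=0$.
It follows that $|q(jg)|\leq C\|g\|^2$ on $\cK_0$, and that $q(w)-q(w')$ has trace norm at most
$CR_0^{-1/4}P$ on $\cK_0$.
The passage from $\cK$ to $\cK_0$ changes the trace in (\ref{ethin}) by at most $CR_0^{-1/2}P$.
So for small $\delta$ and large $R_0$ the trace of $q\circ j$ on $\cK_0$ is at most $-\frac12c_0\alpha P$.
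Now Lemma~\ref{lpull} gives $Cm\geq\frac12c_0\alpha P$.
\end{pf}

\section{A stationary family of solutions}\label{S4}

The trace which we compute in this section is governed by the symbol
\[
\Lambda(\zeta)=|\zeta|\int_0^1\log\Big|\frac{2s+|\zeta|}{2s-|\zeta|}\Big|\;s\,(1-s^2)^{(d-3)/2}\,ds.
\]
Up to a constant, $\Lambda(\zeta)/|\zeta|^2$ is the static Lindhard function of the free Fermi gas.
At $r=|\zeta|$ the integral equals $-\int_{-1}^1\log|r-2s|\,s(1-s^2)^{(d-3)/2}\,ds$.
This convolution is odd, continuous on $\R$ and smooth on $(-2,2)$.
Together with the elementary bounds for $\log\frac{1+x}{1-x}$ this shows that $\Lambda$ is continuous,
that $\Lambda(\zeta)/|\zeta|^2$ is smooth for $|\zeta|<2$, and that
$c(1\wedge|\zeta|^2)\leq\Lambda(\zeta)\leq C(1\wedge|\zeta|^2)$.
Hence by Lemma~\ref{lper}
\begin{equation}\label{eLam}
\int\chi\,\Lambda(D)\chi\geq cP
\quad\mbox{and}\quad
\|\Lambda(D)\chi\|_2^2\leq CP.
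\end{equation}
Let $c_1>0$. A measurable function $V$ with bounded support is called an
{\bf admissible weight} with constant $c_1$ if
\[
c_1(1-\chi)\sigma\leq V\leq1-\chi,\qquad
\int V\leq P/c_1,\qquad
\int V\,\Lambda(D)\chi\leq-c_1P.
\]
Throughout this section $V$ is such a weight, and constants may also depend on $c_1$.

Choose a unit vector $e$ and orthonormal coordinates $x=(y,t)\in\R^{d-1}\times\R$ with $t=x\cdot e$.
We write $\zeta=(\zeta',\zeta_d)$ accordingly, $V_t=V(\cdot,t)$, and $\eta$ for the variable dual to $y$.
A frequency $\eta$ is {\bf propagating} if $|\eta|<1$ and {\bf evanescent} if $|\eta|>1$.
Set $\kappa(\eta)=|1-|\eta|^2|^{1/2}$. For $|\eta|<\sqrt2$ define $\ell=1-\log\kappa$ and
\[
S=\begin{pmatrix}1/\ell&0\\0&1/(\kappa\ell)\end{pmatrix},\qquad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
Extend the entries of $S$ by zero.
Since $|\{\kappa\leq r\}|\leq Cr^2$ for $r\leq1$, they belong to $L_2(\R^{d-1})$.
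Let $\cH$ consist of all $a\in L_2(\R^{d-1},\C^2)$ with spectrum in $\{|\eta|\leq\sqrt2\}$, and let
$H_0=(\kappa\one_{|\eta|<1})(D)J$. This is a bounded skew-adjoint operator on $\cH$.

Let $L$ be a large power of $2$ and set
\[
\gamma=L^{-15},\qquad\beta=L^{-100},\qquad 0<\eps\leq\beta.
\]
Define
\[
X_t=(\kappa\ell)^{-1}(D)V_t^{1/2},\qquad
\Gamma_t=(I+\gamma X_t^*X_t)^{-1/2},\qquad
B_t=S(D)V_t^{1/2}\Gamma_t.
\]
Here $B_t$ maps $L_2(\R^{d-1},\C^2)$ into $\cH$, and $B_t=0$ for large $|t|$. One has
\begin{equation}\label{eB}
\|B_t\|\leq\gamma^{-1/2}
\quad\mbox{and}\quad
\int\|B_t\|_\HS^2\,dt\leq2\int\|X_t\|_\HS^2\,dt\leq CP.
\end{equation}
Let $\cK=\cH\oplus L_2(\R^d,\C^2)$. For $g=(g',g'')\in\cK$ let $a\colon\R\to\cH$ be the solution of
\begin{equation}\label{eode}
\partial_ta=H_0a+B_tu,\qquad
u=-\beta JB_t^*a+u^\eps,\qquad
u^\eps=-\eps B_t^*a+\sqrt{2\eps}\,g''(\cdot,t),
\end{equation}
with $a(t)=e^{tH_0}g'$ near $t=-\infty$. Write $a(t)=A_tg$.
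The damping and the input are balanced as in the fluctuation--dissipation relation \cite{Kub}.

\begin{lemma}\label{lstat}
{\rm (a)} $A_tA_t^*=I$ and $\|A_tA_s^*-e^{(t-s)H_0}\|\leq2\beta\gamma^{-1}|t-s|$ for all $s,t\in\R$.

\noindent
{\rm (b)} $\eps\|B^*a\|_2^2\leq2\|g\|^2$ and $\|u^\eps\|_2\leq3\sqrt\eps\,\|g\|$, with norms in $L_2(\R^d)$.
\end{lemma}
\begin{pf}
`(a)'. Let $U(t,s)$ be the contractive propagator of $H_0-\beta B_tJB_t^*-\eps B_tB_t^*$.
The first two terms are skew-adjoint.
So $\partial_s(U(t,s)U(t,s)^*)=2\eps\,U(t,s)B_sB_s^*U(t,s)^*$.
For $t_0$ near $-\infty$ Duhamel's formula then gives
\[
A_tA_t^*=U(t,t_0)U(t,t_0)^*+2\eps\int_{t_0}^tU(t,s)B_sB_s^*U(t,s)^*\,ds=I.
\]
If $t\geq s$, then $A_t-U(t,s)A_s$ only involves $g''$ at times after $s$. Hence $A_tA_s^*=U(t,s)$.
Now use Duhamel's formula and (\ref{eB}), and take adjoints if $t<s$.

`(b)'. Integrate $\partial_t\|a\|^2\leq-\eps\|B_t^*a\|^2+2\|g''(\cdot,t)\|^2$.
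\end{pf}

By Statement (a) one has $[Y_ta(t)]^2=\int\|Y_t\|_\HS^2\,dt$ for every family of Hilbert--Schmidt operators $Y_t$.
In particular
\begin{equation}\label{egibbs}
[\phi(D)Z_ta(t-s)]_\sigma+[V^{1/2}\phi(D)Z_ta(t-s)]\leq C\,\|\phi\|_2\,\sup_t\|Z_t\|\;P^{1/2}
\end{equation}
for all $s\in\R$, all matrix valued $\phi\in L_2(\R^{d-1})$ and all bounded operators $Z_t$ on $\cH$.

We next associate a solution with $g$.
Put $f=(f_1,f_2)=V^{1/2}\Gamma u$. So $f=0$ on $\Omega$ and $Bu=S(D)f$.
Taking the Fourier transform in $y$, we solve
\begin{equation}\label{esys}
\partial_t\hat w=\hat p+\hat f_1,\qquad
\partial_t\hat p=(|\eta|^2-1)\hat w+\hat f_2.
\end{equation}
For propagating $\eta$ take $(\hat w,\hat p)=S^{-1}\hat a$.
For evanescent $\eta$ take the convolution $(\hat w,\hat p)=G*\hat f$ in $t$, where
\begin{equation}\label{eG}
G(t)=\frac{e^{-\kappa|t|}}2\begin{pmatrix}{\rm sgn}\,t&-1/\kappa\\-\kappa&{\rm sgn}\,t\end{pmatrix},
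\quad\mbox{with multiplier}\quad
\frac{-1}{\tau^2+\kappa^2}\begin{pmatrix}i\tau&1\\\kappa^2&i\tau\end{pmatrix}.
\end{equation}
Let $v=(\nabla_yw,p)$ and $\bw=(w,v)$.
Note that $|SG(t)S^{-1}|\leq Ce^{-\kappa|t|}$ and that $S^{-1}$ is square integrable on $\{|\eta|<\sqrt2\}$.
So the part of $\bw$ with $|\eta|<\sqrt2$ is bounded. The remaining part is in $L_2(\R^d)$.
By (\ref{esys}) one has $\nabla w=v+f_1e$ and $\divv v+w=f_2$.
Therefore $jg=w|_\Omega$ belongs to $\cS$, and Lemma~\ref{lloc} gives
\[
q(jg)=Q(\bw,f),\quad\mbox{where}\quad
Q(\bw,f)=\int(M\bw,\bw)-\RRe\int\theta\,(f_1\overline p+f_2\overline w).
\]
Write $f=f^0+f^\eps$, with $f^0=-\beta V^{1/2}\Gamma JB^*a$, and decompose
\[
\bw=\bw_{\rm pr}+\bw_{\rm low}+\bw_{\rm mid}+\bw_{\rm high}+\bw^\eps
\]
as follows.
The term $\bw_{\rm low}$ contains all frequencies with $\kappa\leq\beta^2$, and
$\bw_{\rm pr}$ contains the other propagating frequencies.
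The terms $\bw_{\rm mid}$ and $\bw_{\rm high}$ are the evanescent parts generated by $f^0$ with
$\beta^2<\kappa\leq1/L$ and with $\kappa>1/L$.
Finally, $\bw^\eps$ is the evanescent part with $\kappa>\beta^2$ generated by $f^\eps$.
Note that $\bw_{\rm pr}=\phi_0(D)a$, where $\phi_0$ is a fixed symbol supported in $\{|\eta|<1\}$, with
$\|\phi_0\|_2\leq C$ and $\|\phi_0\|_\infty\leq C\log L$.
Define
\[
q_0(g)=Q(\bw_{\rm pr}+\bw_{\rm mid}+\bw_{\rm high},f^0)
\quad\mbox{and}\quad
q_1(g)=Q(\bw-\bw^\eps,f^0)-q_0(g).
\]
The main result of this section is the following.

\begin{prop}\label{ptrace}
There are $L$ and $c_2>0$, depending only on $d$ and $c_1$, and a direction $e$, such that for all
$\eps\in(0,\beta]$ the forms $q_0$ and $q_1$ are trace class, $\Tr q_0\leq-4c_2P$, and the trace norm of $q_1$
is at most $c_2P$. Moreover, $[\bw-\bw^\eps]_\sigma+[f^0]\leq CP^{1/2}$.
\end{prop}
\begin{pf}
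In this proof the constants are independent of $L$, $\eps$ and $e$.
For dyadic $r$ let $\pi_r$ be the indicator function of $\{|\eta|>1,\ r/2<\kappa\leq r\}$. Then $\|\pi_r\|_2\leq Cr$.

\step1 We first estimate the sizes of the terms.
By (\ref{egibbs}), (\ref{eB}) and (\ref{eG}),
\[
[\bw_{\rm pr}]_\sigma\leq CP^{1/2},\qquad
[f^0]\leq C\beta P^{1/2},\qquad
[\bw_{\rm high}]\leq CL^2\beta P^{1/2}.
\]
For $1<|\eta|<\sqrt2$ one has $S\hat f=\partial_t\hat a$.
An integration by parts gives $(\hat w,\hat p)=S^{-1}(\hat a+k*\hat a)$ with $|k(t)|\leq C\kappa e^{-\kappa|t|}$.
So by (\ref{egibbs}) and Minkowski's inequality the frequencies with $r/2<\kappa\leq r$, propagating or
evanescent, contribute at most $Cr(1+|\log r|)P^{1/2}$ to $[\bw_{\rm low}]_\sigma$.
Hence $[\bw_{\rm low}]_\sigma\leq C\beta^{3/2}P^{1/2}$.

Next, $S(D)f^0=-\beta BJB^*a$, and for $\beta^2<r\leq1/L$ one has
\[
\pi_r(D)\bw_{\rm mid}(t)=\int\phi_s(D)\,(S(D)f^0)(t-s)\,ds
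\quad\mbox{with}\quad|\phi_s|\leq C\,\pi_r\,e^{-r|s|/2}\log L.
\]
There are $O(\log L)$ values of $r$. So (\ref{egibbs}) gives
$[\bw_{\rm mid}]_\sigma\leq C\beta\gamma^{-1}(\log L)^2P^{1/2}\leq C\beta^{3/4}P^{1/2}$.
This proves the last assertion of the proposition.
It also shows that $q_0$ is trace class and that $q_1$ has trace norm at most $C\beta^{3/2}P$.

\step2 The form $Q(\bw_{\rm pr},f^0)$ has trace zero.
Indeed, let $\Pi$ be the projection onto the frequencies of $\bw_{\rm pr}$.
Then $w_{\rm pr}=\ell(D)\Pi a_1$ and $p_{\rm pr}=(\kappa\ell)(D)\Pi a_2$.
Use $A_tA_t^*=I$ at a fixed point $x$.
The trace of $|v_{\rm pr}|^2-|w_{\rm pr}|^2$ is a multiple of $\int\ell^2(|\eta|^2+\kappa^2-1)\,d\eta=0$,
and that of $\RRe(\overline{w_{\rm pr}}\,v_{\rm pr})$ vanishes as well.
For fixed $t$ the traces of $\RRe\int\theta f^0_1\,\overline{p_{\rm pr}}\,dy$ and
$\RRe\int\theta f^0_2\,\overline{w_{\rm pr}}\,dy$ are
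$\mp\beta\RRe\Tr(\Pi\,\theta V_t^{1/2}\Gamma_t^2V_t^{1/2}\Pi)$. So they cancel.
With Step~1 it follows that
\begin{equation}\label{esplit}
\Tr q_0\leq I_{\rm mid}+I_{\rm high}+C\beta^{3/2}P,
\end{equation}
where $I_{\rm mid}$ is the trace of $2\RRe(\bw_{\rm mid},M\bw_{\rm pr})$ and $I_{\rm high}$ is defined likewise.

We shall compare $a(t)$ with the {\bf free family} $e^{tH_0}g'$.
For this family the maps below are integral operators in $\hat g'$ with square integrable kernels.
So the propagating frequencies contribute to a trace the expression $(2\pi)^{1-d}\sum_\pm\int\ldots d\eta$, in which
the integrand is the value of the form at the plane wave
\begin{equation}\label{eplane}
a=2^{-1/2}(1,\pm i)^T e^{i\xi\cdot x},\qquad\xi=(\eta,\pm\kappa(\eta)).
\end{equation}

\step3 We estimate $I_{\rm mid}$.
Let $\beta^2<r\leq1/L$.
Since $1/\ell\leq1$, one has
$[\pi_r(D)f^0_2]^2\leq\beta^2\int\|\pi_r(D)V_t^{1/2}\|_\HS^2\,dt\leq C\beta^2r^2P$.
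On the support of $\pi_r$ one has $|1-iL\tau|\leq Cr^{-1}(\tau^2+\kappa^2)^{1/2}$.
So (\ref{eG}) gives
\[
[(1-L\partial_t)\pi_r(D)\bw_{\rm mid}]\leq Cr^{-1}[f_1^0]+Cr^{-2}[\pi_r(D)f^0_2]\leq C\beta r^{-1}P^{1/2}.
\]
Thus $|I_{\rm mid}|\leq C\beta P^{1/2}\sum_rr^{-1}K_r$, where
$K_r=[(1+L\partial_t)^{-1}\pi_r(D)M\bw_{\rm pr}]$.
With $Y_t=\pi_r(D)M(\cdot,t)\phi_0(D)$ one has
\[
K_r^2=\iint\frac{e^{-|t-s|/L}}{2L}\,\Tr(Y_tA_tA_s^*Y_s^*)\,ds\,dt
\quad\mbox{and}\quad
\int\|Y_t\|_\HS^2\,dt\leq Cr^2(\log L)^2P.
\]
By Lemma~\ref{lstat}(a) the passage to the free family changes $K_r^2$ by at most
$C\beta\gamma^{-1}Lr^2(\log L)^2P$.
Now consider (\ref{eplane}).
If $\xi+\zeta=\nu+\tau e$ with $\nu\perp e$, then $|\tau|\geq\big||\nu-\zeta|-1\big|$, because $|\xi|=1$.
Hence the free value of $K_r^2$ is at most $C(\log L)^2E_r(e)$, where
\[
E_r(e)=\int(1\wedge|\zeta|^2)|\hat\chi(\zeta)|^2
\int_{\nu\perp e,\;0<|\nu|^2-1\leq r^2}\frac{d\nu}{1+L^2(|\nu-\zeta|-1)^2}\,d\zeta.
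\]
When we average over $e$, the direction of $\nu$ becomes uniformly distributed.
Fix $|\nu|\in[1,2]$ and $s\leq1$.
The condition $\big||\nu-\zeta|-1\big|\leq s$ confines $\nu\cdot\zeta$ to an interval of length $Cs$.
So it holds for a fraction at most $C(s/|\zeta|)^{1/2}$ of the directions.
The average of the inner integral is therefore at most $Cr^2((L|\zeta|)^{-1/2}+L^{-2})$.
By Lemma~\ref{lper} the average of $E_r$ is at most $Cr^2L^{-1/2}P$.
We conclude that
\begin{equation}\label{emid}
|I_{\rm mid}|\leq\beta E(e),
\end{equation}
where $E$ is independent of $\eps$ and has average at most $C(\log L)^2L^{-1/4}P$.

\step4 We turn to $I_{\rm high}$.
Write $\bw_{\rm high}(t)=\int{\bf G}(t-s)f^0(s)\,ds$.
By (\ref{eG}) the multipliers ${\bf G}(t)$ satisfy $\|{\bf G}(t)\|\leq C(L+|t|^{-1})e^{-|t|/(2L)}$.
So $\int|t|\,\|{\bf G}(t)\|\,dt\leq CL^3$.
As in Step~3, the passage to the free family changes $I_{\rm high}$ by at most $C\beta^2\gamma^{-1}L^3P$.
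(To justify the double integral, first impose an upper bound on $\kappa$. The estimate is uniform in this bound.)

In the free family the frequencies of $g'$ contribute additively.
Those with $\kappa\leq L^{-4}$ contribute at most $C\beta L^2\cdot L^{-4}(\log L)P$.
The same bound is valid if $\Gamma$ is replaced by $I$ and the restriction $\kappa>\beta^2$ in $\bw_{\rm pr}$ is dropped.
On the other frequencies $|S|\leq L^4$. Since $\|I-\Gamma_t^2\|_\HS^2\leq\gamma\|X_t\|_\HS^2$,
replacing $\Gamma$ by $I$ there costs at most $C\beta L^6\gamma^{1/2}P$.
So, with a total error of at most $C\beta L^{-1}P$, we may compute $I_{\rm high}$ with $\Gamma=I$ and
with all the plane waves (\ref{eplane}).

For such a wave $w=2^{-1/2}\ell e^{i\xi\cdot x}$, $v=i\xi w$ and $f^0=-\beta\ell^{-2}(i/\xi_d,-1)\,Vw$.
Let $\tilde\bw=(\tilde w,\tilde v)$ be the corresponding $\bw_{\rm high}$ and let $\tilde f$ be the part of $f^0$
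which generates it. Then $\tilde f_1\overline p+\tilde f_2\overline w=0$.
So $\divv(\tilde v\,\overline w+\tilde w\,\overline v)=2(\tilde v\cdot\overline v-\tilde w\,\overline w)$,
and an integration by parts removes $\theta$.
Using (\ref{eG}) and $\tilde v=\nabla\tilde w-\tilde f_1e$ one obtains
\[
\int(M\tilde\bw,\bw)=\int\chi\,(\tilde v\cdot\overline v-\tilde w\,\overline w)
=-\frac\beta2\int\Big(\frac{(\xi\cdot\zeta)(2\xi_d+\zeta_d)}{\xi_d\,h(\xi+\zeta)}-1\Big)
\hat V(\zeta)\overline{\hat\chi(\zeta)}\,d\zeta.
\]
The last integral is over all $\zeta$ with $|\eta+\zeta'|^2>1+L^{-2}$.
Put $\Delta=|\eta+\zeta'|^2-|\eta|^2$.
The two values of $h(\xi+\zeta)$ are $h_\pm=\Delta+\zeta_d^2\pm2\zeta_d\kappa(\eta)$, and
$2\xi\cdot\zeta=h_\pm-|\zeta|^2$.
So the sum of the large bracket over both signs equals $-2|\zeta|^2\Delta/(h_+h_-)$.
Therefore
\begin{equation}\label{ehigh}
I_{\rm high}\leq2(2\pi)^{1-d}\beta\,\RRe\int\Lambda_{e,L}\,\hat V\,\overline{\hat\chi}+C\beta L^{-1}P,
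\end{equation}
where
\[
\Lambda_{e,L}(\zeta)=|\zeta|^2\int_{|\eta|<1,\;|\eta+\zeta'|^2>1+L^{-2}}\frac{\Delta}{h_+h_-}\,d\eta.
\]
The integrand is positive.

\step5 Let $\Lambda_L$ be the average of $\Lambda_{e,L}$ over $e$.
We show that $\Lambda_L$ increases uniformly to a positive multiple of $\Lambda$.

First take $L=\infty$. Let $b=|\zeta'|>0$.
Write $\eta+\zeta'/2=(\nu_1,\nu_\perp)$ with $\nu_1$ along $\zeta'$, and set $R=(1-|\nu_\perp|^2)^{1/2}$.
(If $d=2$, then $R=1$ and there is no integration over $\nu_\perp$.)
The domain of integration is $|R-b/2|<\nu_1<R+b/2$. Moreover,
\[
\Delta=2b\nu_1
\quad\mbox{and}\quad
h_+h_-=4|\zeta|^2\nu_1^2+\zeta_d^2(|\zeta|^2-4R^2).
\]
At the endpoints $h_+h_-=(2Rb\mp|\zeta|^2)^2$.
If $\varphi$ is the angle between $e$ and $\zeta$, then $b=|\zeta|\sin\varphi$, and integration over $\nu_1$ gives
\[
\Lambda_{e,\infty}(\zeta)=\frac{|\zeta|\sin\varphi}2\int_{|\nu_\perp|<1}
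\log\Big|\frac{2R\sin\varphi+|\zeta|}{2R\sin\varphi-|\zeta|}\Big|\,d\nu_\perp.
\]
With respect to $\sin^{d-1}\varphi\,d\varphi\,d\nu_\perp$, the set $\{R\sin\varphi>s\}$ has measure proportional to
$\int_{\sin\varphi>s}(\sin^2\varphi-s^2)^{(d-2)/2}\sin\varphi\,d\varphi$, and hence to $(1-s^2)^{(d-1)/2}$.
Thus $\Lambda_\infty$ is a positive multiple of $\Lambda$.

By Fatou's lemma $\Lambda_L$ is lower semicontinuous.
So Dini's theorem gives uniform convergence on compact sets.
If $|\zeta|\geq10$ and $|\eta+\zeta'|^2\leq2$, then $h_\pm\geq c|\zeta|^2$.
Hence $\Lambda_\infty-\Lambda_L\leq C|\zeta|^{-2}$ for $|\zeta|\geq10$, and the convergence is uniform on $\R^d$.

\step6 Since $\|V\|_2^2\leq CP$ and $0\leq\Lambda_\infty-\Lambda_L\leq\Lambda_\infty$, Lemma~\ref{lper} gives
\[
\Big|\int(\Lambda_\infty-\Lambda_L)\,\hat V\,\overline{\hat\chi}\Big|
\leq C\,\|\Lambda_\infty-\Lambda_L\|_\infty^{1/2}\,P.
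\]
Combine (\ref{esplit}), (\ref{emid}) and (\ref{ehigh}) with the last condition on an admissible weight.
We have bounded $\Tr q_0$ by a function of $e$ which is independent of $\eps$ and whose average is at most
$-(c-o(1))\beta P$ as $L\to\infty$.
Fix a large $L$ and then choose $e$ where this function does not exceed its average.
\end{pf}

\section{The thick case}\label{S5}

First we show that an admissible weight exists if Proposition~\ref{pthin} does not apply.

\begin{lemma}\label{lweight}
There exists an $\alpha>0$, depending only on $d$, with the following property.
For all $\delta$ and $R_0$ as in Section~{\rm\ref{S3}} there is a $c_1>0$ such that
every $\Omega$ with $|\Omega_0|<\alpha P$ has an admissible weight with constant $c_1$.
\end{lemma}
\begin{pf}
Take $\alpha\leq1$, so that $\Omega_2\neq\emptyset$. Let $R\geq R_0$.
By mollification there is a smooth $\vartheta$ with values in $[0,1]$ which equals $1$ within distance $R$ of $\Omega_2$,
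vanishes outside $U=\{\dist(\cdot,\Omega_2)\leq3R\}$, and satisfies $|\nabla^l\vartheta|\leq C_lR^{-l}$ for all $l$.
If $x\in U$, then $|\Omega\cap B(x,3R+2)|\geq\delta$.
Integrating over $U\setminus\Omega$ and using Lemma~\ref{lper} gives $|U\setminus\Omega|\leq C\delta^{-1}R^{d+1}P$.
The derivatives of $\vartheta$ vanish outside $(U\setminus\Omega)\cup\Omega_1$.
Hence $\|\nabla^{d+1}\vartheta\|_2^2\leq C\delta^{-1}R^{-d-1}P$.

Let $\psi$ be a smooth cut-off function, equal to $1$ near $0$ and supported in the unit ball.
Then $(\psi\Lambda)(D)\chi=-\divv(\nabla k*\chi)$ for a Schwartz function $k$, and
$\|\nabla k*\chi\|_1\leq CP$ by Lemma~\ref{lper}. Therefore
\[
\Big|\int\vartheta\,\Lambda(D)\chi\Big|
\leq C\|\nabla\vartheta\|_\infty P+C\|\nabla^{d+1}\vartheta\|_2\,\|\Lambda(D)\chi\|_2
\leq C\delta^{-1/2}R^{-1}P.
\]
Now $\vartheta(1-\chi)=\vartheta+(1-\vartheta)\chi-\chi$ and $0\leq(1-\vartheta)\chi\leq\chi_0$.
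So by (\ref{eLam})
\[
\int\vartheta(1-\chi)\,\Lambda(D)\chi\leq(C\delta^{-1/2}R^{-1}+C\alpha^{1/2}-c)P.
\]
Choose $\alpha$ small and then $R$ large.
Then $V=\frac12(1-\chi)(\vartheta+c'\sigma)$ is admissible if $c'>0$ is small enough.
\end{pf}

\begin{prop}\label{pthick}
For all $c_1>0$ there is a $c>0$, depending only on $c_1$ and $d$, such that $m\geq cP$ whenever
$\Omega$ has an admissible weight with constant $c_1$.
\end{prop}
\begin{pf}
We use the notation of Section~\ref{S4} and fix $L$, $c_2$ and $e$ as in Proposition~\ref{ptrace}.
Constants may now depend on $L$.

\step1 Set $Og=(\sigma^{1/2}\bw_{\rm pr},B^*a)$.
Then $|q_0(g)|\leq C\|Og\|_2^2$. Moreover, $(Og)(t)=O_ta(t)$ with $\int\|O_t\|_\HS^2\,dt\leq CP$.
Let $W_t$ be a unitary fundamental solution for $H_0-\beta B_tJB_t^*$.
If $g'=0$, then
\[
(Og)(t)=\int_{-\infty}^tO_tW_t\,W_s^*B_s\,u^\eps(s)\,ds.
\]
Apply Lemma~\ref{lmat} and Lemma~\ref{lstat}(b).
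They give a subspace $\cK'\subset L_2(\R^d,\C^2)$ with $\dim\cK'\leq CP$ such that
$[Og]^2\leq C\eps P$ on the orthogonal complement of $\cK_1=\cH\oplus\cK'$.
So the trace of $q_0$ on $\cK_1$ is at most $-4c_2P+C\eps P$.

On $\cK_1$ one has $[u^\eps]^2\leq C\eps^2P+4\eps\dim\cK'\leq C\eps P$.
Also $\|\bw^\eps\|_2+\|f^\eps\|_2\leq C\|u^\eps\|_2$.
Hence $q\circ j-q_0-q_1$ has trace norm at most $C\eps^{1/2}P$ on $\cK_1$.
Fix $\eps$ small, depending only on $d$ and $c_1$. From here on constants may depend on $\eps$.
Lemma~\ref{lpull} gives orthonormal $g_1,\ldots,g_n\in\cK_1$ with $n\leq m$ and $\sum_iq_0(g_i)\leq-c_2P$.
Let $a_i$ and $u_i$ be the corresponding solutions of (\ref{eode}).
By Lemma~\ref{lstat}(b),
\begin{equation}\label{eu}
\sum_i\big(\|B^*a_i\|_2^2+\|u_i\|_2^2\big)\leq Cm.
\end{equation}
Consequently
\begin{equation}\label{elower}
\sum_i\int\sigma\,|\phi_0(D)a_i|^2\geq cP-Cm.
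\end{equation}

\step2 Suppose that the proposition is false.
Then there is a sequence of sets, with admissible weights, along which $m/P\to0$.
We rotate them so that $e$ is always the same, and we omit the index of the sequence.
We shall show that the left side of (\ref{elower}) is $o(P)$, which is a contradiction.

Let $\cM=\{(\eta,\pm):|\eta|<\sqrt2,\ |\eta|\neq1\}$ be the set of {\bf modes}.
Using the eigenvectors $2^{-1/2}(1,\pm i)^T$ of $J$, we identify row valued symbols with functions on $\cM$.
The operator $H_0$ becomes multiplication by $i\omega$, where $\omega(\eta,\pm)=\pm\kappa(\eta)\one_{|\eta|<1}$.
By (\ref{egibbs}) we may pass to a subsequence along which
\[
b(\phi_1,\phi_2)=\lim\frac1P\sum_i\int V\,\phi_1(D)a_i\;\overline{\phi_2(D)a_i}
\]
exists for all $\phi_1,\phi_2\in L_2(\cM)$.
The form $b$ is bounded and positive semidefinite.

\step3 Let $s_1,s_2\in L_2(\cM)$ be the rows of $S$. We claim that $b(s_1,s_1)=b(s_2,s_2)=0$.

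Let $0<s\leq\frac12$ and let $E_t$ be the spectral projection of $\Gamma_t$ for $[0,s)$.
Its rank is at most $2s^2\|X_t\|_\HS^2$.
Since $B^*a_i=\Gamma V^{1/2}S(D)a_i$, it follows from (\ref{eu}) and Lemma~\ref{lstat}(a) that
\begin{align*}
\sum_i\|V^{1/2}S(D)a_i\|_2^2
&\leq Cs^{-2}m+\int\|E_tV_t^{1/2}S(D)\|_\HS^2\,dt\\
&\leq Cs^{-2}m+C\big(s^2r^{-2}+\|S\one_{\kappa\leq r}\|_2^2\big)P
\end{align*}
for all $r\in(0,1)$.
Divide by $P$ and pass to the limit. Then let $s\downarrow0$ and finally $r\downarrow0$.

\step4 Consider two modes at which $\nabla\omega$ takes different values.
We claim that $b(\phi_1,\phi_2)=0$ if $\phi_1,\phi_2\in C_c^\infty(\cM)$ are supported close enough to these modes.
The proof is a positive commutator argument in the relative position of two waves, in the manner of
the interaction Morawetz inequality \cite{CKSTT}. For related space-time bounds on density matrices see \cite{CHP}.

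Cut off the remainder in the first order Taylor expansion of $\omega$ at each of the two modes.
This gives real functions $\omega_1,\omega_2$ on $\R^{d-1}$, each the sum of an affine function and a $C_c^\infty$-function,
and a unit vector $\nu$, such that $\omega_k=\omega$ near the $k$-th mode and
$\inf\nu\cdot\nabla\omega_1>\sup\nu\cdot\nabla\omega_2$.
The functions $z_{k,i}=\phi_k(D)a_i$ satisfy
\[
\partial_tz_{k,i}=i\omega_k(D)z_{k,i}+\psi_k(D)V^{1/2}\Gamma u_i,
\qquad\psi_k=\phi_kS\in C_c^\infty.
\]
Constants in this step may depend on these symbols.
Let $\rho_t(y,y')=\sum_iz_{1,i}(y,t)\overline{z_{2,i}(y',t)}$.
This is the kernel of $\phi_1(D)R_t\phi_2(D)^*$, where $R_t=\sum_i(\,\cdot\,,a_i(t))\,a_i(t)$.
One has $0\leq R_t\leq A_tA_t^*=I$, and $R_t$ has rank at most $m$. Hence
\begin{equation}\label{erho}
\|\rho_t\|_2^2\leq Cm,\qquad
\sup_y\int|\rho_t(y,y')|^2\,dy'+\sup_{y'}\int|\rho_t(y,y')|^2\,dy\leq C.
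\end{equation}
Furthermore $\partial_t\rho=iT\rho+N$, where $T=\omega_1(D_y)-\omega_2(-D_{y'})$ and $N$ is the sum of two source terms.

Put $r=\nu\cdot(y-y')$. Then $i[T,r]$ is a multiplier which is bounded below by a positive constant.
For $K\geq1$ let $\Phi(r)=\arctan(r/K)$ and $\Psi(r)=(1+r^2/K^2)^{-1/2}$. One has
\[
\big|\Phi(r_1)-\Phi(r_2)-K^{-1}(r_1-r_2)\Psi(r_1)\Psi(r_2)\big|
\leq CK^{-2}(1+|r_1-r_2|)^3\,\Psi(r_1)\Psi(r_2).
\]
The non-affine parts of $\omega_1$ and $\omega_2$ have Schwartz kernels.
So Schur's test gives $i[T,\Phi]=K^{-1}\Psi\,(i[T,r]+O(K^{-1}))\,\Psi\geq c\,\Psi^2$ for a fixed large $K$.
Integrate
\[
\partial_t(\Phi\rho,\rho)=-(i[T,\Phi]\rho,\rho)+2\RRe(N,\Phi\rho)
\]
over $t$. Then $\int\|\Psi\rho_t\|_2^2\,dt\leq Cm+C\int|(N_t,\Phi\rho_t)|\,dt$.

Let $F_t$ be the operator with kernel $\Phi\rho_t$. The first source term contributes
\[
\Big|\sum_i\big(\Gamma_tu_i(t),V_t^{1/2}\psi_1(D)^*F_t\,\phi_2(D)a_i(t)\big)\Big|
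\leq C\Big(\sum_i\|u_i(t)\|^2\Big)^{1/2}\,\|V_t^{1/2}\psi_1(D)^*F_t\|_\HS,
\]
where we used $R_t\leq I$.
Since $\psi_1(D)$ has an integrable kernel, (\ref{erho}) bounds the square of the last factor by $C\int V_t\,dy$.
The second source term is treated in the same way, with $y$ and $y'$ interchanged.
So by (\ref{eu})
\[
\int\|\Psi\rho_t\|_2^2\,dt\leq C(m+\sqrt{mP})=o(P).
\]
The function $\rho_t(y,\cdot)$ has spectrum in a fixed compact set, so it is reproduced by a Schwartz kernel.
Therefore $|\rho_t(y,y)|^2\leq C\int\Psi^2|\rho_t(y,y')|^2\,dy'$.
Thus $\iint|\rho_t(y,y)|^2\,dy\,dt=o(P)$, and the claim follows from $\|V\|_2^2\leq CP$.

\step5 Let $U\subset\R^{d-1}$ be an open ball with $0\notin\overline U$, and let $\one_U$ denote the indicator function
of the set of modes with $\nabla\omega\in U$. All these modes are propagating.
The modes with $\nabla\omega\in\partial U$ form a null set.
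By Step~4, a partition of unity and density, $b(\one_Us_k,(1-\one_U)s_k)=0$.
By Step~3 also $b(\one_Us_k,s_k)=0$.
So $\one_Us_1$ and $\one_Us_2$ lie in the null space of $b$.

The map $\nabla\kappa$ is an odd diffeomorphism from the unit ball onto $\R^{d-1}$.
Hence the propagating modes with a given value of $\nabla\omega$ form a pair $(\eta,+)$, $(-\eta,-)$.
On such a pair $s_1$ and $s_2$ are non-zero multiples of $(1,1)$ and $(1,-1)$.
By Lebesgue's differentiation theorem, a function which is orthogonal to all $\one_Us_k$ vanishes on the propagating modes.
We conclude that $b(\phi,\phi)=0$ for every $\phi\in L_2(\cM)$ which is supported on the propagating modes.

\step6 It remains to pass from the weight $V$ to the weight $\sigma$.
For every continuous $F\geq0$ one has
\[
\int\sigma F=\iint_{|x-x'|<1}(1-\chi(x))\,\chi(x')\,(F(x)+F(x'))\,dx'\,dx
\leq\frac2{c_1}\int V(x)\sup_{|z|\leq1}F(x+z)\,dx.
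\]
For a multi-index $l=(l',l_d)$ let $\phi^{(l)}$ be the symbol of $\phi_0(D)\partial_y^{l'}H_0^{l_d}$.
These symbols are uniformly bounded and supported in $\{|\eta|<1\}$.
Apply Duhamel's formula to (\ref{eode}), and expand the translation in $y$ and the group $e^{tH_0}$ in power series.
For $x=(y,t)$ this gives
\[
\sup_{|z|\leq1}|(\phi_0(D)a_i)(x+z)|
\leq\sum_l\frac1{l!}\Big(|(\phi^{(l)}(D)a_i)(x)|+\int_{t-1}^{t+1}|(\phi^{(l)}(D)B_su_i(s))(y)|\,ds\Big).
\]
With (\ref{eu}) it follows that
\[
\frac1P\sum_i\int\sigma\,|\phi_0(D)a_i|^2
\leq C\sum_l\frac1{l!}\;\frac1P\sum_i\int V\,|\phi^{(l)}(D)a_i|^2+C\,\frac mP.
\]
The factors of $1/l!$ are uniformly bounded by (\ref{egibbs}), and each of them tends to zero by Step~5.
So the left side tends to zero. This contradicts (\ref{elower}).
\end{pf}

\begin{pf}[Proof of Theorem~\ref{tindex}]
Take $\alpha$ from Lemma~\ref{lweight} and then $\delta$ and $R_0$ from Proposition~\ref{pthin}.
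If $|\Omega_0|\geq\alpha P$, apply Proposition~\ref{pthin}.
Otherwise apply Lemma~\ref{lweight} and Proposition~\ref{pthick}.
\end{pf}

\section{Applications}\label{S6}

We return to general $\lambda>0$ and estimate $\Per_r(\Omega)$ in several situations.

\subsection{Fractal and perforated sets}

If the set and its complement both have positive density along the boundary, then the whole boundary layer counts.

\begin{cor}\label{clayer}
Let $\lambda,b>0$. Suppose that every ball $B$ of radius $\frac12\lambda^{-1/2}$ with centre on $\partial\Omega$
satisfies $|B\cap\Omega|\geq b|B|$ and $|B\setminus\Omega|\geq b|B|$. Then
\[
N_N(\lambda)-N_D(\lambda)\geq c\,b^2\,\lambda^{d/2}\,
\big|\{x\in\R^d:\dist(x,\partial\Omega)<\lambda^{-1/2}\}\big|.
\]
\end{cor}
\begin{pf}
Scale to $\lambda=1$ and take a maximal disjoint family of such balls, say with $n$ members.
The layer has measure at most $Cn$, whereas $\int_{|z|\leq1}|\Omega\setminus(\Omega+z)|\,dz\geq cb^2n$.
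\end{pf}

Suppose that the density condition holds at all small scales and that $\partial\Omega$ has positive lower
Minkowski content in dimension $D$.
Then $N_N(\lambda)-N_D(\lambda)\geq c_\Omega\,\lambda^{D/2}$ for {\em all} large $\lambda$.
No self-similarity is required.
For the Koch snowflake, with $D=\log4/\log3$, both counting functions differ from the Weyl term by
$O(\lambda^{D/2})$, see \cite{Lap}. So in that case the order is exact.

\begin{exam}
Let $K\subset(0,1)^d$ be compact with $|K|=\delta\leq\frac12$ and let $n\geq1$ be an integer.
Remove the sets $(k+K)/n$, with $k\in{\bf Z}^d$, from $(0,1)^d$, and call the result $\Omega$.
Counting pairs of points in the same cell shows that the mean of $|\Omega\setminus(\Omega+z)|$ over
$z\in(-\frac1n,\frac1n)^d$ is at least $2^{-d-1}\delta$. By subadditivity and Theorem~\ref{tmain},
\[
N_N(\lambda)-N_D(\lambda)\geq c\,\delta\,\min(\lambda^{d/2},\,n\,\lambda^{(d-1)/2})
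\]
for all $\lambda>0$, whatever the shape of the holes.\hfill$\Box$
\end{exam}

\subsection{Perimeter and shifts of the index}

Let $\Per(\Omega)\in(0,\infty]$ be the total variation of $\nabla\one_\Omega$.
Statement (a) below contains the order conjectured in \cite{SF}.
Statements (b) and (c) contain the inequalities in Conjectures~1 and~2 of \cite{FG}.
For the cube, $N_N(\lambda)-N_D(\lambda)=O(\lambda^{(d-1)/2})$ by separation of variables.
So the exponents are optimal.

\begin{cor}
There is a $c>0$, depending only on $d$, such that the following holds for every non-empty bounded open $\Omega\subset\R^d$.
\begin{itemize}
\item[\rm(a)]
$\liminf_{\lambda\to\infty}\lambda^{-(d-1)/2}(N_N(\lambda)-N_D(\lambda))\geq c\Per(\Omega)$.
\item[\rm(b)]
$\mu_{k+n}<\lambda_k$ for all $k\geq1$, where $n=\lceil c\,k^{1-1/d}\rceil$.
\item[\rm(c)]
If $\Omega$ is convex, then one may take $n=\lceil c\Per(\Omega)\,(k/|\Omega|)^{1-1/d}\rceil$ in {\rm(b)}.
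\end{itemize}
\end{cor}
\begin{pf}
`(a)'. The difference quotients of $\one_\Omega$ converge to its partial derivatives as distributions.
So $\liminf_{r\downarrow0}\Per_r(\Omega)\geq\Per(\Omega)/(2d)$.

`(b)'. Scale so that $\lambda_k=1$. Then $|\Omega|\geq ck$ by the Li--Yau inequality \cite{LY}.
Choose $R$ with $|B(0,R)|=2|\Omega|$.
The mean of $|\Omega\cap(\Omega+z)|$ over this ball is at most $|\Omega|/2$.
So $(1+R)P\geq|\Omega|/2$ by Lemma~\ref{lper}, and $P\geq ck^{1-1/d}$.
Now use $N_D(1)\geq k$.

`(c)'. Scale as before. Let $B(0,\rho)$ be a largest ball in $\Omega$, after a translation.
Since $\lambda_1\geq\pi^2/(4\rho^2)$ for convex sets \cite{Pro}, one has $\rho\geq1$.
Every line which meets $\frac12\Omega$ cuts $\Omega$ in a segment of length at least $1$.
So for each unit vector $z$ the measure $|\Omega\setminus(\Omega+z)|$ is at least the area of the projection
of $\frac12\Omega$ along $z$.
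Cauchy's surface area formula gives $P\geq c\Per(\Omega)$. Finally, $k/|\Omega|\leq C$.
\end{pf}

\subsection{The Dirichlet-to-Neumann operator}

Suppose that $\Omega$ has a Lipschitz boundary and that $\lambda>0$ is not a Dirichlet eigenvalue.
Let $D_\lambda$ be the Dirichlet-to-Neumann operator of $-\Delta-\lambda$ in $L_2(\partial\Omega)$.
Arendt and ter Elst showed that $D_\lambda$ is the operator associated with the form
$\int_\Omega|\nabla w|^2-\lambda|w|^2$ on $H^1(\Omega)$ and the non-injective trace map.
The trace map is injective on the weak solutions of $-\Delta w=\lambda w$, and it carries the restriction of this form
to the closed form of $D_\lambda$ (\cite{AE}, Subsection~4.4, Corollary~2.4 and Theorem~2.5).
Since the trace map is compact, $D_\lambda$ has compact resolvent.
So after scaling the number of its negative eigenvalues is $m$, and Theorem~\ref{tindex} takes the following form.

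\begin{cor}
The operator $D_\lambda$ has at least $c\,\lambda^{(d-1)/2}\Per_{1/\sqrt\lambda}(\Omega)$ negative eigenvalues,
counted with multiplicity. The constant $c>0$ depends only on $d$, and not on the Lipschitz character of $\Omega$.
\end{cor}

\begin{thebibliography}{CKSTT}

\bibitem[AE]{AE}
W. Arendt and A.F.M. ter Elst, Sectorial forms and degenerate differential operators.
{\em J. Operator Theory} {\bf 67} (2012), 33--72.

\bibitem[Ber]{Ber}
M.V. Berry, Distribution of modes in fractal resonators.
In {\em Structural stability in physics}, Springer, Berlin, 1979, 51--53.

\bibitem[CHP]{CHP}
T. Chen, Y. Hong and N. Pavlovi\'c, Global well-posedness of the NLS system for infinitely many fermions.
{\em Arch. Ration. Mech. Anal.} {\bf 224} (2017), 91--123.

\bibitem[CKSTT]{CKSTT}
J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao,
Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$.
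{\em Comm. Pure Appl. Math.} {\bf 57} (2004), 987--1014.

\bibitem[Fil1]{Fil1}
N. Filonov, On an inequality between Dirichlet and Neumann eigenvalues for the Laplace operator.
{\em St. Petersburg Math. J.} {\bf 16} (2005), 413--416.

\bibitem[Fil2]{Fil2}
N. Filonov, Inequalities between Dirichlet and Neumann eigenvalues in large dimensions.
arXiv:2606.30120.

\bibitem[FG]{FG}
P. Freitas and M. Gama, On the (growing) gap between Dirichlet and Neumann eigenvalues.
arXiv:2405.18079.

\bibitem[Fri]{Fri}
L. Friedlander, Some inequalities between Dirichlet and Neumann eigenvalues.
{\em Arch. Rational Mech. Anal.} {\bf 116} (1991), 153--160.

\bibitem[GK]{GK}
I.C. Gohberg and M.G. Kre\u{\i}n, {\em Theory and applications of Volterra operators in Hilbert space}.
Amer. Math. Soc., Providence, 1970.

\bibitem[Hat]{Hat}
L. Hatcher, Geometric inequalities between Dirichlet and Neumann eigenvalues.
arXiv:2504.18517.

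\bibitem[Kub]{Kub}
R. Kubo, The fluctuation-dissipation theorem.
{\em Rep. Prog. Phys.} {\bf 29} (1966), 255--284.

\bibitem[Lap]{Lap}
M.L. Lapidus, Fractal drum, inverse spectral problems for elliptic operators and a partial resolution of the
Weyl--Berry conjecture. {\em Trans. Amer. Math. Soc.} {\bf 325} (1991), 465--529.

\bibitem[LW]{LW}
H.A. Levine and H.F. Weinberger, Inequalities between Dirichlet and Neumann eigenvalues.
{\em Arch. Rational Mech. Anal.} {\bf 94} (1986), 193--208.

\bibitem[LY]{LY}
P. Li and S.-T. Yau, On the Schr\"odinger equation and the eigenvalue problem.
{\em Comm. Math. Phys.} {\bf 88} (1983), 309--318.

\bibitem[Pay]{Pay}
L.E. Payne, Inequalities for eigenvalues of membranes and plates.
{\em J. Rational Mech. Anal.} {\bf 4} (1955), 517--529.

\bibitem[Pro]{Pro}
M.H. Protter, A lower bound for the fundamental frequency of a convex region.
{\em Proc. Amer. Math. Soc.} {\bf 81} (1981), 65--70.

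\bibitem[Roh]{Roh}
J. Rohleder, Inequalities between Neumann and Dirichlet Laplacian eigenvalues on planar domains.
arXiv:2306.12922.

\bibitem[Saf1]{Saf1}
Yu. Safarov, On the comparison of the Dirichlet and Neumann counting functions.
arXiv:0812.2554.

\bibitem[Saf2]{Saf2}
Yu. Safarov, Lower bounds for the counting function of integral operators.
arXiv:1308.4078.

\bibitem[SF]{SF}
Yu.G. Safarov and N.D. Filonov, Asymptotic estimates of the difference between the Dirichlet and Neumann
counting functions. {\em Funct. Anal. Appl.} {\bf 44} (2010), 286--294.

\end{thebibliography}

\end{document}
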